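\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathcal{A}}
\newcommand{\Bil}{\mathcal{B}}
\newcommand{\Dom}{\mathcal{D}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\Fun}{\mathcal{F}}
\newcommand{\Pot}{\mathcal{V}}
\newcommand{\Mon}{\mathscr{M}}
\newcommand{\class}{\mathscr{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Generic rigidity of symplectic billiards]{Generic spectral determination and rigidity of symplectic billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
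The area spectrum of a convex planar domain collects the actions of the periodic orbits of its symplectic billiard. Fierobe, Sorrentino and Vig, and independently Baracco, Bernardi and Nardi, proved that axially symmetric domains close to an ellipse admit no nontrivial symmetric deformation preserving this spectrum. We show that a generic domain, with no symmetry and no closeness to an ellipse, is determined by its area spectrum among all $\class^7$ domains, up to area-preserving affine maps. We also extend the deformation theorem from a neighborhood of the ellipses to an open and dense set of axially symmetric domains.
\end{abstract}

\maketitle

\section{Introduction}

Three points $x_0,x_1,x_2$ on the boundary of a strictly convex planar domain $\Omega$ follow each other in the \emph{symplectic billiard} of Albers and Tabachnikov \cite{AT} when the chord $x_0x_2$ is parallel to the tangent at $x_1$. Periodic orbits are critical points of the action $\sum_j\det(x_j,x_{j+1})$. The closure of the set of their actions is the \emph{area spectrum} $\Sp(\Omega)$. Call two domains \emph{equivalent} if an affine map of determinant $\pm1$ sends one to the other. Equivalent domains have the same area spectrum, and the inverse problem is the converse.

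\medskip
\noindent\textbf{Question.} \emph{Does $\Sp(\Omega)$ determine $\Omega$ up to equivalence? Is it at least true that a deformation with constant area spectrum consists of equivalent domains?}

\subsection{Main results}
Let $\Dom^r$ be the set of bounded convex domains whose boundary is $\class^r$ and has positive curvature. Let $\Sym^r\subset\Dom^r$ consist of those that are symmetric about the horizontal axis. A family of symmetric domains whose axis moves continuously can be brought into $\Sym^r$ by rigid motions. With the $\class^r$ topology on support functions, $\Dom^r$ and $\Sym^r$ are Baire spaces.

\begin{theorem}[Generic uniqueness]\label{thm:A}
Let $7\le r\le\infty$, and let $\mathcal X$ be $\Dom^r$ or $\Sym^r$. There is a residual set $\mathcal R\subset\mathcal X$ with the following property: if $\Omega\in\mathcal R$ and $\tilde\Omega\in\Dom^7$ satisfy $\Sp(\tilde\Omega)=\Sp(\Omega)$, then $\tilde\Omega$ is equivalent to $\Omega$.
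\end{theorem}

The domain $\tilde\Omega$ need not be generic, symmetric or close to $\Omega$. The spectra are compared as sets, without marking by rotation numbers. In particular, the domains of $\mathcal R$ are rigid under all deformations, symmetric or not.

For symmetric deformations, rigidity holds on an open set.

\begin{theorem}[Open and dense rigidity]\label{thm:B}
There is an open set $\mathcal U\subset\Sym^7$ that contains all ellipses of $\Sym^7$ and has the following properties.
\begin{enumerate}
\item $\mathcal U\cap\Sym^r$ is dense in $\Sym^r$ for every $7\le r\le\infty$.
\item If $(\Omega_\tau)_{\tau\in I}$ is a continuous path in $\Sym^7$ with $\Omega_0\in\mathcal U$ and $\Sp(\Omega_\tau)=\Sp(\Omega_0)$ for all $\tau$, then every $\Omega_\tau$ is equivalent to $\Omega_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not answer the Question for every domain. The exceptional set is meager in Theorem~\ref{thm:A} and closed and nowhere dense in Theorem~\ref{thm:B}. We do not know whether it is empty.
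\end{remark}

Both theorems come from one formula. Let $k$ be the affine curvature of $\partial\Omega$. For fixed $p$ and large $q$, the actions of the orbits of rotation number $p/q$ form a small cluster. Up to a normalization, higher harmonics and an error term, the width of this cluster is
\[
\Big|\widehat k_q+\frac{p^2}{30q}\sum_{l\neq0}\frac{\widehat k_l}{l}\,\widehat k_{q-l}\Big|.
\]
The first term gives only the moduli of the high Fourier coefficients of $k$. The second term can be isolated by varying $p$. If $k$ contains a small wave of high frequency $M$, this term displays the \emph{low} coefficients $\widehat k_l$ in the clusters $q=M+l$. Two waves of frequencies $M$ and $M+1$ interfere and reveal their phases as well. A generic domain contains such waves at infinitely many scales.

\subsection{Background}
The closest earlier results are those of Fierobe, Sorrentino and Vig \cite{FSV} and of Baracco, Bernardi and Nardi \cite{BBN}. Both papers prove rigidity of axially symmetric domains near an ellipse under differentiable symmetric deformations. Theorem~\ref{thm:B} contains this statement. Away from ellipses, \cite{FSV} confines symmetric isospectral deformations to finitely many directions, and suggests using rotation numbers other than $1/q$. We use them to remove the remaining directions.

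These papers adapt the work of De Simoi, Kaloshin and Wei \cite{DKW} on nearly circular Birkhoff billiards. We take from \cite{DKW,FSV} the use of symmetric orbits, of Sard's theorem and of a linear isospectral operator. Fierobe, Kaloshin and Sorrentino \cite{FKS} treat dihedrally symmetric Birkhoff tables near any ellipse, removing a finite-dimensional kernel by means of KAM curves. Helfter \cite{He} proves generic local rigidity of Mather's $\beta$-function along finite-dimensional families of analytic standard maps. Generic dynamical properties of symplectic billiards are studied in \cite{BBG}.

Clusters of nearly glancing orbits, and a non-coincidence condition to isolate them, go back to Marvizi and Melrose \cite{MM}; see also Hezari and Zelditch \cite{HZ}. Their widths for analytic Birkhoff and outer billiards are estimated in \cite{MRT}. Rotation numbers $p/q$ with $p>1$ are used in the work of Huang, Kaloshin and Sorrentino \cite{HKS} on Birkhoff's conjecture. Recovering phases by interference with a reference wave is the principle of holography \cite{Ga}.

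\subsection{Outline of the paper}
Section~\ref{sec:def} fixes the notation and states the two results on periodic orbits that we need, Propositions~\ref{prop:spectrum} and~\ref{prop:expansion}. Section~\ref{sec:A} proves Theorem~\ref{thm:A}, and Section~\ref{sec:B} proves Theorem~\ref{thm:B}. Appendix~\ref{app:affine} explains how to perturb the affine curvature of a closed curve, and Appendix~\ref{app:ellipse} treats the ellipse. Appendices~\ref{app:estimates} and~\ref{app:spectrum} prove the two propositions.

\section{Definitions and statements}\label{sec:def}

We write $\NN=\{1,2,\dots\}$. For an integer $s\ge0$, $H^s$ is the Sobolev space on $\RR/\ZZ$ with norm $\|f\|_s^2=\sum_n(1+|n|)^{2s}|\widehat f_n|^2$. It is an algebra for $s\ge1$, and in that case
\begin{equation}\label{eq:harm}
\sum_{j\ge1}|\widehat f_{jq}|\le Cq^{-s}\|f\|_s .
\end{equation}

\subsection{Symplectic billiard map and area spectrum}
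Let $h$ be the support function of $\Omega\in\Dom^7$, let $\varrho=h+h''$ be the radius of curvature, and let $x(\phi)$ be the boundary point with outer normal $(\cos\phi,\sin\phi)$. An \emph{orbit of type $(p,q)$} is a sequence $(\phi_j)$ with
\[
0<\phi_{j+1}-\phi_j<\pi,\qquad \phi_{j+q}=\phi_j+2\pi p,
\]
such that the points $x_j=x(\phi_j)$ obey the reflection law. We do not require $q$ to be the least period. Let $\Sp_{p,q}(\Omega)$ be the set of actions $\sum_{j=0}^{q-1}\det(x_j,x_{j+1})$ of these orbits. Then $\Sp(\Omega)$ is the closure of $\bigcup\Sp_{p,q}(\Omega)$.

We denote by $a$ the area of $\Omega$, by $L$ its affine perimeter, and by
\[
v=\frac12\int_0^{2\pi}h(\phi)\varrho(\phi+\pi)\,d\phi
\]
the mixed area of $\Omega$ and $-\Omega$. Minkowski's inequality gives $v\ge a$, with equality only for centrally symmetric domains. The Rogers--Shephard inequality gives $v\le2a$. See \cite{Sch} for both.

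Call a subset of $\RR$ \emph{thin} if it can be covered by $O(\delta^{-2/7})$ intervals of length $\delta$ as $\delta\to0$.

\begin{proposition}[Structure of the spectrum]\label{prop:spectrum}
Let $\Omega\in\Dom^7$.
\begin{enumerate}
\item Each $\Sp_{p,q}(\Omega)$ is compact and thin.
\item For every $T$ there is $C$ such that each $\alpha\in\Sp_{p,q}(\Omega)$ with $\alpha\le T$ is within $Cq^{-2}$ of $2pa$ or of $(q-2p)v$.
\item For fixed $p$, every element of $\Sp_{p,q}(\Omega)$ equals $2pa-\dfrac{p^3L^3}{6q^2}+O(q^{-4})$.
\item No neighborhood of $2a$ or of $v$ meets $\Sp(\Omega)$ in a thin set.
\end{enumerate}
\end{proposition}

By (2), taking the closure only adds points of $2a\NN\cup v\NN$. Hence $\Sp(\Omega)$ has measure zero.

\subsection{Affine curvature and generating function}
Rescale $\Omega$ to have affine perimeter $1$, which divides areas by $L^3$. Parametrize the new boundary by $\gamma:\RR/\ZZ\to\RR^2$ with $\det(\gamma',\gamma'')=1$, starting at the point with outer normal $(1,0)$. Then $\gamma'''=-k\gamma'$ for a function $k=k_\Omega$, which we call the \emph{curvature} of $\Omega$.

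The map $\Omega\mapsto k_\Omega$ is continuous from $\Dom^r$ to $\class^{r-4}$, and $k_\Omega$ is even if $\Omega\in\Sym^r$. Two domains with the same $L$ are equivalent if their curvatures differ by a change of variable $t\mapsto\pm t+t_0$.

For any real $k\in H^3$, let $W(u,\cdot)$ solve $y''+ky=0$ with $y(u)=0$ and $y'(u)=1$. Put
\[
D(x,y)=\iint_{x<u<w<y}W(u,w)\,du\,dw .
\]
If $k=k_\Omega$, then $W(u,w)=\det(\gamma'(u),\gamma'(w))$, and $D(x,y)$ is twice the area cut off by the chord $\gamma(x)\gamma(y)$. So a polygon with parameters $t_j$, where $t_{j+q}=t_j+p$, has action
\[
2pa-L^3\Fun(t),\qquad \Fun(t)=\sum_{j=0}^{q-1}D(t_j,t_{j+1}).
\]
The function $\Fun$ is defined even when $k$ is not the curvature of a closed curve.

\subsection{Nearly glancing orbits}\label{sub:V}
Let $p,q$ be coprime and let $\omega=p/q$. The \emph{phase} of a sequence with $t_{j+q}=t_j+p$ is $\frac1q\sum_{j=0}^{q-1}(t_j-j\omega)$.

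Suppose that, for every $\theta$, the restriction of $\Fun$ to the sequences of phase $\theta$ has exactly one critical point $t(\theta;k)$ whose steps $t_{j+1}-t_j$ lie in a given small interval around $\omega$. Suppose also that it is $\class^1$ in $(\theta,k)$. We then set
\[
\Pot_{p,q}(\theta;k)=\Fun(t(\theta;k)).
\]
This function has three properties.
\begin{enumerate}
\item[(V1)] It is $1/q$-periodic in $\theta$, and even if $k$ is even. This follows from uniqueness.
\item[(V2)] All partial derivatives of $\Fun$ at $t(\theta;k)$ equal $\Pot_{p,q}'(\theta)/q$. So if $k=k_\Omega$ and $\Pot_{p,q}'(\theta)=0$, then $2pa-L^3\Pot_{p,q}(\theta)\in\Sp_{p,q}(\Omega)$.
\item[(V3)] Its derivative with respect to $k$ in a direction $m$ is $\sum_j\dot D(t_j,t_{j+1})$, where $\dot D$ is the derivative of $D$ at fixed endpoints.
\end{enumerate}
We define its normalized Fourier coefficients $X^j_{p,q}(k)$ and its normalized oscillation by
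\begin{gather*}
\Pot_{p,q}(\theta;k)=\text{const}+\frac{6p}{(2\pi q)^4}\sum_{j\ne0}X^j_{p,q}(k)e^{2\pi ijq\theta},\\
\delta_{p,q}(k)=\frac{(2\pi q)^4}{24p}\big(\max\Pot_{p,q}-\min\Pot_{p,q}\big).
\end{gather*}
These satisfy
\begin{equation}\label{eq:osc}
|X^1_{p,q}|\le2\delta_{p,q},\qquad \big|\delta_{p,q}-|X^1_{p,q}|\big|\le\sum_{j\ge2}|X^j_{p,q}|.
\end{equation}

Finally, define a symmetric bilinear map $\Bil$ by
\[
\widehat{\Bil(k,m)}_n=\sum_{l\neq0}\frac{\widehat k_l\widehat m_{n-l}+\widehat m_l\widehat k_{n-l}}{l}.
\]
For $s\ge1$ it satisfies $\|\Bil(k,m)\|_s\le C\|k\|_s\|m\|_s$.

\begin{proposition}[Expansion of the clusters]\label{prop:expansion}
For $p\in\NN$ and $R>0$ there is $q_0(p,R)$, nondecreasing in $R$, such that $\Pot_{p,q}(\cdot\,;k)$ is defined for $\|k\|_3<R$ and all $q\ge q_0(p,R)$ prime to $p$. The steps are required to satisfy $|t_{j+1}-t_j-\omega|\le\omega^{5/2}$. Moreover:
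\begin{enumerate}
\item $\Pot_{p,q}=p^3/(6q^2)+O(q^{-4})$.
\item If $\Omega\in\Dom^7$ and $q$ is large in terms of $\Omega$ and $p$, then the diameter of $\Sp_{p,q}(\Omega)$ is $24pL^3(2\pi q)^{-4}\delta_{p,q}(k_\Omega)$.
\item Let $s\ge3$ and $\|k\|_s<R$, and let $q$ be large in terms of $p,s,R$. Then for $m\in H^s$ and $j\ge1$,
\begin{align}
dX^j_{p,q}(k)m&=\frac{\widehat m_{jq}}{j^4}+\frac{p^2}{30qj^3}\widehat{\Bil(k,m)}_{jq}+\rho_j,\label{eq:lin}\\
X^j_{p,q}(k)&=\frac{\widehat k_{jq}}{j^4}+\frac{p^2}{60qj^3}\widehat{\Bil(k,k)}_{jq}+\rho'_j,\label{eq:nonlin}
\end{align}
where $\sum_j|\rho_j|\le Cq^{-s-2}\|m\|_s$, $\sum_j|\rho'_j|\le Cq^{-s-2}$ and $C=C(p,s,R)$.
\end{enumerate}
\end{proposition}

\section{Recovering the curvature from the area spectrum}\label{sec:A}

A tilde marks the quantities attached to $\tilde\Omega$ or to $\tilde k$.

\subsection{Matching the clusters}
We call $\Omega$ \emph{non-coincident} if $v/a$ is irrational and no periodic orbit has its action in $2a\NN$. This condition is residual in $\Dom^r$ and in $\Sym^r$, by Lemma~\ref{lem:noncoinc}.

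\begin{proposition}\label{prop:match}
Let $\Omega,\tilde\Omega\in\Dom^7$ have the same area spectrum, with $\Omega$ non-coincident. Then $\tilde L=L$. Moreover, for each $p$,
\[
\delta_{p,q}(\tilde k)\le\delta_{p,q}(k)
\]
for all large $q$ prime to $p$, and the inequality is strict for only $O(Q^{6/7})$ values $q\le Q$.
\end{proposition}

\begin{proof}
Let $\Sp^*$ be the set of points having no neighborhood that meets the common spectrum in a thin set. By Proposition~\ref{prop:spectrum},
\[
\{v,2a\}\subset\Sp^*\subset v\NN\cup2a\NN,
\]
and the same holds with $\tilde v,\tilde a$. Since $v\le2a$ and $\tilde v\le2\tilde a$, we get $v=\min\Sp^*=\tilde v$. As $2a\notin v\NN$, we have $2a\in2\tilde a\NN$. Then $\tilde a/v$ is irrational, so in the same way $2\tilde a\in2a\NN$. Hence $\tilde a=a$.

Fix $p$. We have $2pa\notin v\NN$. By Proposition~\ref{prop:spectrum} and non-coincidence, in a small punctured neighborhood of $2pa$ the spectrum coincides with both sides of
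\begin{equation}\label{eq:local}
\bigcup_{q\text{ large}}\Sp_{p,q}(\Omega)=\tilde E\cup\bigcup_{q\text{ large}}\Sp_{p,q}(\tilde\Omega).
\end{equation}
Here $\tilde E$ is a thin set, coming from orbits of $\tilde\Omega$ of bounded period. By Proposition~\ref{prop:spectrum}(3), the clusters $\Sp_{p,q}(\Omega)$ with $q\le Q$ and $q$ large are $cQ^{-3}$-separated. So $\tilde E$ meets only $O(Q^{6/7})$ of them.

Take $p=1$. The clusters are then nonempty for large $q$, by (V2). The map $\alpha\mapsto(6(2a-\alpha))^{-1/2}$ sends $\Sp_{1,q}(\Omega)$ to $L^{-3/2}q+O(1/q)$, and similarly for $\tilde\Omega$. Put $\lambda=(L/\tilde L)^{3/2}$. By \eqref{eq:local}, the distance from $\lambda q$ to $\ZZ$ tends to $0$, so $\lambda\in\NN$. If $\lambda\ge2$, then all clusters $\Sp_{1,q}(\Omega)$ with $q$ large and $\lambda\nmid q$ lie in $\tilde E$, which is too many. Thus $\tilde L=L$.

For any $p$, \eqref{eq:local} and Proposition~\ref{prop:spectrum}(3) now give
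\[
\Sp_{p,q}(\tilde\Omega)\subset\Sp_{p,q}(\Omega)\subset\Sp_{p,q}(\tilde\Omega)\cup\tilde E
\]
for large $q$. Proposition~\ref{prop:expansion}(2) concludes the proof.
\end{proof}

\subsection{Reference waves}
Put $b_l=\widehat k_l/l$ for $l\ne0$ and $b_0=0$. For an integer $\Lambda\ge2$ and $z\in\mathbb C$, define
\begin{multline*}
\Delta_{\Lambda,z}(k,\tilde k)=\min_{|\tilde z|=|z|}\Big(\big|\re(\tilde b_{-1}\tilde z)-\re(b_{-1}z)\big|\\
+\sum_{l=2}^{\Lambda}\Big||\tilde b_l+\tilde z\tilde b_{l-1}|-|b_l+zb_{l-1}|\Big|\Big).
\end{multline*}

For each $\Lambda$ fix two distinct primes $p_1,p_2>\Lambda+1$. We say that $\tilde k\in H^3$ is a \emph{$(\Lambda,R)$-partner} of $k$ if $\|k\|_3,\|\tilde k\|_3<R$ and the following holds for each $p\in\{1,p_1,p_2\}$. For all $q\ge\max(R,q_0(p,R))$ prime to $p$ we have $\delta_{p,q}(\tilde k)\le\delta_{p,q}(k)$, and for every $Q$ at most $RQ^{6/7}$ of these $q\le Q$ give a strict inequality. A $(\Lambda,R)$-partner remains one when $R$ increases.

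\begin{proposition}\label{prop:waves}
Fix $\Lambda\ge2$, $R\in\NN$ and $z\in\mathbb C$, with $z$ real if $\mathcal X=\Sym^r$. Let $\mathcal Y(\Lambda,z,R)$ be the set of $\Omega\in\mathcal X$ such that $k_\Omega$ has a $(\Lambda,R)$-partner $\tilde k$ with $\Delta_{\Lambda,z}(k_\Omega,\tilde k)\ge1/R$. Then $\mathcal Y(\Lambda,z,R)$ is nowhere dense in $\mathcal X$.
\end{proposition}

\begin{proof}
Suppose that it is dense in a nonempty open set $O$. Choose a $\class^\infty$ domain $\Omega_0\in O$, with curvature $k_0$. If $r<\infty$, let $s=r-4$. If $r=\infty$, choose $s\ge3$ so that $O$ contains a $\class^{s+4}$-neighborhood of $\Omega_0$ in $\mathcal X$.

Let $N\to\infty$ and put $\epsilon=N^{-s-19/20}$. Choose a set $\mathcal N$ of $\lfloor N^{9/10}\rfloor$ integers in $[N,7N/5]$, congruent to $1$ modulo $p_1p_2$ and at mutual distance at least $N^{1/10}/3$. Let
\[
\psi(t)=2\epsilon\re\sum_{M\in\mathcal N}e^{2\pi iMt}\big(1+ze^{2\pi it}\big).
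\]
Then $\|\psi\|_{\class^s}=O(N^{-1/20})$, and $\psi$ is even if $z$ is real.

By Lemma~\ref{lem:closing}, $k_0+\psi+\zeta$ is the curvature of a domain in $O$, where $\zeta\to0$ in a fixed finite-dimensional space of smooth functions. By density, some domain of $\mathcal Y(\Lambda,z,R)$ has a curvature $k$ within $N^{-2}$ of this function in $H^s$. Thus $k\to k_0$ in $H^s$, and
\begin{equation}\label{eq:khat}
\widehat k_n=\widehat\psi_n+O(N^{-2}n^{-s})\qquad(n\ge N/2).
\end{equation}
Let $\tilde k$ be a partner of $k$ with $\Delta_{\Lambda,z}(k,\tilde k)\ge1/R$. All constants below are independent of $N$.

\smallskip
\emph{Step 1: $\tilde k$ is bounded in $H^s$.}
By \eqref{eq:osc} and \eqref{eq:nonlin}, the sequence $q^s\delta_{1,q}(k)$, taken over large $q$, is bounded in $\ell^2$. Suppose that $\tilde k$ is bounded in $H^\sigma$, where $3\le\sigma<s$. Then \eqref{eq:osc} and \eqref{eq:nonlin} give, for large $q$,
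\begin{equation}\label{eq:boot}
|\widehat{\tilde k}_q|\le2\delta_{1,q}(k)+q^{-1}\big|\widehat{\Bil(\tilde k,\tilde k)}_q\big|+Cq^{-\sigma-2}.
\end{equation}
Hence $\tilde k$ is bounded in $H^{\sigma+1}$. By induction it is bounded in $H^s$, and then \eqref{eq:boot} holds with $\sigma=s$.

\smallskip
\emph{Step 2: the higher harmonics are negligible.}
Let $f$ stand for $k$ or $\tilde k$. The positive frequencies of $\psi$ lie in $[N,3N/2]$. So \eqref{eq:khat}, \eqref{eq:nonlin} and \eqref{eq:harm} give $\delta_{1,q}(k)\le|\widehat\psi_q|+O(N^{-1}q^{-s})$ for $q\ge7N/8$. With \eqref{eq:boot}, this yields
\begin{equation}\label{eq:fhat}
|\widehat f_n|\le2|\widehat\psi_n|+O(N^{-1}n^{-s})\qquad(n\ge7N/8).
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:para}
\frac12\widehat{\Bil(f,f)}_n=\sum_{0<|l|\le n/8}\frac{\widehat f_l}{l}\widehat f_{n-l}+O(n^{-s-1}).
\end{equation}

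For $n\ge2N$, \eqref{eq:fhat} and \eqref{eq:para} show that $\widehat{\Bil(f,f)}_n=O(N^{-1}n^{-s})$. Using \eqref{eq:khat}, \eqref{eq:nonlin} and \eqref{eq:boot} again, we get $\delta_{1,n}(k)=O(N^{-2}n^{-s})$ and then $\widehat f_n=O(N^{-2}n^{-s})$ for $n\ge2N$. Therefore $\sum_{j\ge2}|X^j_{p,q}(f)|=O(N^{-s-2})$ for $q\ge N$ and $p\in\{1,p_1,p_2\}$. Since $N^{-s-2}=o(\epsilon/N)$,
\begin{equation}\label{eq:width}
\delta_{p,q}(f)=\Big|\widehat f_q+\frac{p^2}{60q}\widehat{\Bil(f,f)}_q\Big|+o(\epsilon/N)\qquad(q\ge N).
\end{equation}

\smallskip
\emph{Step 3: reading the low modes.}
For $M\in\mathcal N$ and $0\le l\le\Lambda$, the integer $M+l$ is prime to $p_1p_2$. Since $9/10>6/7$, we can choose $M\in\mathcal N$ such that
\[
\delta_{p,M+l}(\tilde k)=\delta_{p,M+l}(k)\qquad(0\le l\le\Lambda,\ p\in\{1,p_1,p_2\}).
\]

Put $c_l=\widehat{\tilde k}_{M+l}/\epsilon$. By \eqref{eq:fhat}, $c_0$ and $c_1$ are bounded, and $c_l\to0$ for $2\le l\le\Lambda$. Consider \eqref{eq:para} with $n=M+l$. The other elements of $\mathcal N$ contribute $o(\epsilon)$, because the tails of $\sum|\widehat f_l/l|$ are uniformly small. Also $N^{-s-1}=o(\epsilon)$. So \eqref{eq:width} and \eqref{eq:khat} give
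\begin{equation}\label{eq:read}
\Big|c_l+\frac{p^2}{30M}(c_0\tilde b_l+c_1\tilde b_{l-1})\Big|
=\Big|c_l^0+\frac{p^2}{30M}(b_l+zb_{l-1})\Big|+o(1/N),
\end{equation}
where $c^0_0=1$, $c^0_1=z$, and $c^0_l=0$ for $l\ge2$.

Pass to a subsequence along which $c_0$, $c_1$ and all $b_l,\tilde b_l$ converge. For $l=0,1$, \eqref{eq:read} gives $|c_0|\to1$ and $|c_1|\to|z|$. Let $\tilde z=\lim c_1/c_0$, so that $|\tilde z|=|z|$.

For $l=0$, expand both moduli to first order in $1/M$, and subtract the relation for $p=1$ from that for $p=p_1$. In the limit we obtain $\re(\tilde b_{-1}\tilde z)=\re(b_{-1}z)$.

For $2\le l\le\Lambda$, \eqref{eq:read} shows that $30Mc_l$ is bounded, so we may assume that it converges to some $y$. In the limit,
\[
\big|y+p^2c_0(\tilde b_l+\tilde z\tilde b_{l-1})\big|^2=p^4|b_l+zb_{l-1}|^2 .
\]
Both sides are quadratic polynomials in $p^2$, and they agree at three points. Their leading coefficients are therefore equal, that is, $|\tilde b_l+\tilde z\tilde b_{l-1}|=|b_l+zb_{l-1}|$.

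Thus $\Delta_{\Lambda,z}(k,\tilde k)\to0$ along the subsequence, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
Let $\mathcal R$ be the set of non-coincident $\Omega\in\mathcal X$ that satisfy $\widehat k_l\neq0$ for all $l\ge1$ and belong to no $\mathcal Y(\Lambda,z,R)$. Here $\Lambda$ and $R$ range over the integers, and $z$ ranges over $\QQ+i\QQ$, or over $\QQ$ if $\mathcal X=\Sym^r$. This set is residual by Proposition~\ref{prop:waves} and Lemmas~\ref{lem:nonzero} and~\ref{lem:noncoinc}.

Let $\Omega\in\mathcal R$ and $\Sp(\tilde\Omega)=\Sp(\Omega)$. By Proposition~\ref{prop:match}, $\tilde L=L$, and for each $\Lambda$ the function $\tilde k$ is a $(\Lambda,R)$-partner of $k$ for all large $R$. Hence $\Delta_{\Lambda,z}(k,\tilde k)=0$ for all $\Lambda$ and all rational $z$.

By continuity and compactness, for every $z\in\mathbb C$ (every $z\in\RR$ in the symmetric case) there is $\tilde z$ with $|\tilde z|=|z|$ such that
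\[
\re(\tilde b_{-1}\tilde z)=\re(b_{-1}z),\qquad |\tilde b_l+\tilde z\tilde b_{l-1}|=|b_l+zb_{l-1}|\quad(l\ge2).
\]
Letting $|z|\to\infty$ gives $|\tilde b_l|=|b_l|$ for all $l\ge1$.

Put $w_1=\overline{b_1}=-b_{-1}$ and $w_l=\overline{b_l}\,b_{l-1}$ for $l\ge2$. Then $|\tilde w_l|=|w_l|\neq0$, and the relations above become
\[
\re(\tilde w_l\tilde z)=\re(w_lz)\qquad(l\ge1).
\]
Take $z=\overline{w_n}$, which is real in the symmetric case. The relation for $l=n$ is the equality case of the Cauchy--Schwarz inequality, so $\tilde z=\overline{\tilde w_n}$.

The plane vectors $(w_l)$ and $(\tilde w_l)$ therefore have the same Gram matrix, and so they differ by one orthogonal map. A translation of the variable of $\tilde k$ rotates all $\tilde w_l$ by the same arbitrary angle, and $t\mapsto-t$ conjugates them. After such a change of variable, $\tilde w_l=w_l$ for all $l$. By induction $\tilde b_l=b_l$ for all $l\ge1$, so $\tilde k-k$ is constant.

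The solutions of $y''+ky=0$ are the functions $\det(u,\gamma')$ with $u\in\RR^2$. Every nonzero solution is thus periodic with exactly two zeros per period, and the same is true for $\tilde k$. Sturm's comparison theorem forces $\tilde k=k$. Hence $\tilde\Omega$ is equivalent to $\Omega$. \qed

\section{Isospectral operator and proof of Theorem \ref{thm:B}}\label{sec:B}

In this section all functions are even. By (V1), $0$ and $1/(2q)$ are critical points of $\Pot_{p,q}$. We put
\[
\Phi_{p,q}(k)=\frac{(2\pi q)^4}{24p}\Big(\Pot_{p,q}(0;k)-\Pot_{p,q}\big(\tfrac1{2q};k\big)\Big)=\sum_{j\ge1\text{ odd}}X^j_{p,q}(k).
\]

Let $k_*$ be the curvature of a domain of $\Sym^7$. The \emph{test functionals} at $k_*$ are the $\Phi_{p,q}$ with $q\ge q_0(p,\|k_*\|_3+1)$ prime to $p$. For the ellipse, where $k_*=4\pi^2$, we add the finitely many remaining $\Phi_{1,q}$ with $q\ge3$, which are defined in Appendix~\ref{app:ellipse}. All test functionals are $\class^1$ on a common neighborhood of $k_*$ in $H^3$.

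Let $\Mon$ be the monodromy map of Appendix~\ref{app:affine}, which takes the same value at the curvatures of all domains. The \emph{linear isospectral operator} at $k_*$ is
\[
T_{k_*}m=\big(d\Mon(k_*)m,\ (d\Phi(k_*)m)_\Phi\big),\qquad m\in H^3\text{ even},
\]
where $\Phi$ runs over the test functionals.

\begin{lemma}\label{lem:gain}
Let $s\ge3$, let $\|k_0\|_s,\|k_1\|_s<R$, and put $k_\tau=(1-\tau)k_0+\tau k_1$. Suppose that $m\in H^s$ satisfies $\int_0^1d\Phi_{1,q}(k_\tau)m\,d\tau=0$ for all $q\ge q_1$. Then $\|m\|_{s+1}\le C(s,R,q_1)\|m\|_s$.
\end{lemma}

\begin{proof}
Put $u_q=\sum_{j\text{ odd}}j^{-4}\widehat m_{jq}$. By \eqref{eq:lin}, for some $q_2=q_2(s,R,q_1)$,
\[
\sum_{q\ge q_2}q^{2s+2}|u_q|^2\le C\|m\|_s^2 .
\]
On sequences indexed by $q\ge q_2$, the map $(\widehat m_q)\mapsto(u_q-\widehat m_q)$ has norm at most $\sum_{j\ge3}j^{-4}<1$ in $\ell^2$ with weight $q^\sigma$, for every $\sigma\ge0$. A Neumann series gives the claim.
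\end{proof}

\begin{proposition}\label{prop:local}
Suppose that $T_{k_*}$ is injective. Then $k_*$ has a neighborhood $O(k_*)$ in $H^3$ such that $L$ and $k$ are constant along every continuous isospectral path in $\Sym^7$ whose curvatures lie in $O(k_*)$.
\end{proposition}

\begin{proof}
Consider such a path, in a neighborhood where the test functionals are defined. For $\theta\in\{0,1/(2q)\}$, the number $2pa_\tau-L_\tau^3\Pot_{p,q}(\theta;k_\tau)$ depends continuously on $\tau$. By (V2) it lies in a fixed set of measure zero, so it is constant. Taking $p=1$ and $q\to\infty$, Proposition~\ref{prop:expansion}(1) shows that $a_\tau$ and $L_\tau$ are constant. Hence all test functionals are constant along the path.

It remains to show that they separate the curvatures of symmetric domains near $k_*$. If not, there are curvatures $k_i\ne\tilde k_i$ tending to $k_*$ on which $\Mon$ and all test functionals agree. By Lemma~\ref{lem:gain}, the functions $m_i=(k_i-\tilde k_i)/\|k_i-\tilde k_i\|_3$ are bounded in $H^4$. A subsequence converges in $H^3$ to some $m$ with $\|m\|_3=1$. Since $\Mon$ and the test functionals are $\class^1$, we get $T_{k_*}m=0$, a contradiction.
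\end{proof}

\begin{proposition}\label{prop:dense}
For $7\le r\le\infty$, the domains $\Omega$ for which $T_{k_\Omega}$ is injective are dense in $\Sym^r$.
\end{proposition}

\begin{proof}
Fix a $\class^\infty$ symmetric domain with curvature $k_0$, and an integer $s\ge3$. Let $N\to\infty$ through the factorials, and put
\[
\epsilon=N^{-s-1/2},\qquad\psi=2\epsilon\cos(2\pi Nt),\qquad k=k_0+\psi+\zeta,
\]
with $\zeta$ given by Lemma~\ref{lem:closing}. The corresponding symmetric domains converge in $\class^{s+4}$ to the given one. It suffices to show that $T_k$ is injective for large $N$.

Otherwise, along a subsequence, there are $m\in\ker T_k$ with $\|m\|_3=1$. Repeated use of Lemma~\ref{lem:gain} bounds $m$ in $H^{s+1}$. We may thus assume that $m\to m^\infty$ in $H^3$, with $m^\infty\ne0$.

Fix $l\ge1$ and a prime $p>l$. For large $N$ we have $p\mid N$, so $q=N+l$ is prime to $p$. Subtract $d\Phi_{1,q}(k)m=0$ from $d\Phi_{p,q}(k)m=0$. The first term of \eqref{eq:lin} cancels, and we get
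\[
\sum_{j\text{ odd}}j^{-3}\widehat{\Bil(k,m)}_{jq}=O(N^{-s-1}).
\]
The function $\Bil(k_0+\zeta,m)$ is bounded in $H^{s+1}$, so by \eqref{eq:harm} it contributes $O(N^{-s-1})$ to this sum. On the other hand, for $n>N$,
\[
\widehat{\Bil(\psi,m)}_n=\epsilon\sum_\pm\Big(\pm\frac1N+\frac1{n\mp N}\Big)\widehat m_{n\mp N}.
\]
Hence $\Bil(\psi,m)$ contributes $\epsilon(\widehat m_l/l+o(1))$. Since $N^{-s-1}=o(\epsilon)$, we conclude that $\widehat{m^\infty}_l=0$.

So $m^\infty$ is a constant. It also satisfies $d\Mon(k_0)m^\infty=0$, which implies $\int m^\infty(\gamma_1')^2dt=0$ by Lemma~\ref{lem:closing}. Hence $m^\infty=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\mathcal U$ be the set of $\Omega\in\Sym^7$ whose curvature lies in the interior of one of the sets $O(k_*)$ of Proposition~\ref{prop:local}. It is open. It contains the ellipses by Proposition~\ref{prop:ellipse}, and it satisfies (1) by Proposition~\ref{prop:dense}.

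Consider a path as in (2). The set of $\tau$ with $(L_\tau,k_\tau)=(L_0,k_0)$ is closed, and it is open by Proposition~\ref{prop:local}. It is therefore the whole interval.
\end{proof}

\appendix

\section{Affine curvature}\label{app:affine}

Given $k$, let $\gamma$ solve $\gamma'''=-k\gamma'$ with $\det(\gamma',\gamma'')=1$. The frame
\[
F=\begin{pmatrix}\gamma'&\gamma''&\gamma\\0&0&1\end{pmatrix}
\qquad\text{satisfies}\qquad
F'=F\begin{pmatrix}0&-k&1\\1&0&0\\0&0&0\end{pmatrix}.
\]
The \emph{monodromy} $\Mon(k)=F(0)^{-1}F(1)$ is a smooth function of $k\in\class^0$ with values in the five-dimensional group $SL_2(\RR)\ltimes\RR^2$. It is the identity exactly when $\gamma$ is $1$-periodic.

\begin{lemma}\label{lem:closing}
Let $k_0$ be the curvature of $\Omega_0$, with parametrization $\gamma=(\gamma_1,\gamma_2)$. Let $Z$ be the span of the functions $\gamma_i'\gamma_j'$ and $\det(\gamma,\gamma')\gamma_i'$. Then $\dim Z=5$, and $\ker d\Mon(k_0)$ is the $L^2$-orthogonal complement of $Z$.

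If $\Omega_0$ is $\class^\infty$, there is a smooth map $\psi\mapsto\zeta(\psi)\in Z$, defined near $0$ in $\class^0$ with $\zeta(0)=0$, such that $k_0+\psi+\zeta(\psi)$ is the curvature of a domain. This domain tends to $\Omega_0$ in $\class^{s+4}$ as $\psi\to0$ in $\class^s$. It is symmetric if $\Omega_0$ is symmetric and $\psi$ is even.
\end{lemma}

\begin{proof}
By variation of constants, $d\Mon(k_0)m$ is conjugate, up to sign, to the affine vector field
\[
Y\longmapsto\int_0^1m\,\det(\gamma',Y-\gamma)\,\gamma'\,dt .
\]
This identifies the kernel.

Suppose that $P(\gamma')+\det(\gamma,\gamma')\ell(\gamma')=0$, with $P$ a quadratic form and $\ell$ a linear form. Recall that $\gamma'$ takes all directions. If $\ell=0$, then $P=0$. If $\ell\neq0$, then $P$ vanishes on $\ker\ell$, so $P=\ell\cdot\det(u,\cdot)$ for some vector $u$. Then $\det(\gamma+u,\gamma')\equiv0$, which is impossible. Thus $\dim Z=5$, and $d\Mon(k_0)$ is invertible on $Z$.

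The implicit function theorem gives a unique small $\zeta(\psi)\in Z$ with trivial monodromy. We integrate with the same initial frame and rescale to the affine perimeter of $\Omega_0$. The resulting closed curve is close to $\partial\Omega_0$, and hence convex. In the symmetric case $Z$ is invariant under $t\mapsto-t$, so $\zeta(\psi)$ is even by uniqueness.
\end{proof}

\begin{lemma}\label{lem:nonzero}
For each $l\ge1$, the condition $\widehat k_l\ne0$ is open and dense in $\Dom^r$ and in $\Sym^r$.
\end{lemma}

\begin{proof}
Openness is clear. In both spaces, the $\class^\infty$ domains whose boundary is not analytic near $\gamma(0)$ are dense. Let $\Omega_0$ be one of them.

We claim that $\cos2\pi lt\notin Z$. Otherwise $G(\gamma,\gamma')=\cos2\pi lt$ for a polynomial $G$ that is homogeneous of degree two in $\gamma'$. The derivative of this identity and the identity $\det(\gamma',\gamma'')=1$ are two linear equations for $\gamma''$. They are independent at $t=0$, since their linear parts take the values $2$ and $0$ on $\gamma'(0)$ and the second is nonzero. So $\gamma$ solves an analytic differential equation near $t=0$, a contradiction.

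Let $m\ne0$ be the projection of $\cos2\pi lt$ on $Z^\perp$. It is smooth, and even in the symmetric case. We have $\zeta(\tau m)=o(\tau)$. Along $k_0+\tau m+\zeta(\tau m)$, the derivative of $\re\widehat k_l$ at $\tau=0$ is therefore $\|m\|_0^2>0$.
\end{proof}

\section{Symplectic billiard in an ellipse}\label{app:ellipse}

For $k=4\pi^2$ we have $D(x,x+\eps)=(2\pi\eps-\sin2\pi\eps)/(2\pi)^3$, whose second derivative in $\eps$ is positive for $0<\eps<1/2$. So for every $q\ge3$, the sequence $t_j=\theta+j/q$ is a nondegenerate critical point of $\Fun$ among those of phase $\theta$. The implicit function theorem then defines $\Pot_{1,q}$ and $\Phi_{1,q}$ for $k$ near $4\pi^2$, as in Section~\ref{sub:V}.

\begin{proposition}\label{prop:ellipse}
The operator $T_{4\pi^2}$ is injective.
\end{proposition}

\begin{proof}
The variation of $W$ is $\dot W(u,u')=-\int_u^{u'}W(u,w)W(w,u')m(w)\,dw$. Hence
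\[
\dot D(x,y)=-\frac1{(2\pi)^4}\int_x^ym(w)\big(1-\cos2\pi(w-x)\big)\big(1-\cos2\pi(y-w)\big)dw .
\]

Let $\alpha=2\pi/q$ and $\chi(w)=(1-\cos w)(1-\cos(\alpha-w))$. The function $(\partial^2+1)(\partial^2+4)\chi$ is constant. The derivatives of $\chi$ of order at most two agree at $0$ and $\alpha$, and $\chi'''(\alpha)-\chi'''(0)=6\sin\alpha$. Integrating by parts, we find
\[
\int_0^\alpha\chi(w)e^{inw}dw=\frac{-6\sin\alpha}{(n^2-1)(n^2-4)}
\]
for every nonzero multiple $n$ of $q$.

Let $T_{4\pi^2}m=0$, and put $u_n=\widehat m_n/((n^2-1)(n^2-4))$ for $n\ge3$. By (V3), $\sum_{j\text{ odd}}u_{jq}=0$ for all $q\ge3$. Choose $q$ maximizing $q^2|u_q|$. Then $|u_q|\le|u_q|\sum_{j\ge3}j^{-2}$, so $u=0$. Thus $m$ is a trigonometric polynomial of degree at most $2$. These polynomials form the space $Z$ of the ellipse. Since $m\perp Z$, we get $m=0$.
\end{proof}

\section{Estimates of periodic orbits}\label{app:estimates}

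We prove Proposition~\ref{prop:expansion} and Proposition~\ref{prop:spectrum}(3). Let $s\ge3$ and $\|k\|_s<R$. Constants depend only on $p,s,R$, and $q$ is large. The symbol $O_\sigma(\cdot)$ denotes a bound in $H^\sigma$.

\subsection{The generating function}
Iterating the integral equation for $W$ gives $D(x,x+\eps)=\eps^3/6+E(x,\eps)$, where
\begin{equation}\label{eq:series}
E(x,\eps)=\sum_{i\ge1}(-1)^i\eps^{2i+3}\int_{0<\alpha_1<\dots<\alpha_i<1}P_i(\alpha)\prod_{n=1}^ik(x+\alpha_n\eps)\,d\alpha
\end{equation}
and $P_i=\frac14\alpha_1^2(\alpha_2-\alpha_1)\cdots(\alpha_i-\alpha_{i-1})(1-\alpha_i)^2$. The term $i=1$ is
\[
E^k(x,\eps)=-\frac14\int_x^{x+\eps}(w-x)^2(x+\eps-w)^2k(w)\,dw .
\]

Composition with a map $\theta\mapsto\theta+c+u(\theta)$, with $u$ small in $H^{s-1}$, is uniformly bounded on $H^\sigma$ for $\sigma\le s-1$. This follows from the chain rule, since $s-1\ge2$; see \cite{IKT}. Let $\|\xi\|_{s-1}\le\omega$ and $\|\eta\|_{s-1}\le\omega^2$. Estimating \eqref{eq:series} term by term, we obtain for $i+j\le2$
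\begin{equation}\label{eq:Ebound}
\partial_x^i\partial_\eps^jE(\theta+\xi,\omega+\eta)=O_{s-\max(1,i+j)}(\omega^{5-j}).
\end{equation}
For $E-E^k$ the same bounds hold with an extra factor $\omega^2$. For the derivative $\dot E$ of $E$ in a direction $m$, and for $\dot E-E^m$, the corresponding bounds hold with an extra factor $\|m\|_s$. All of them also hold pointwise, because $H^3\subset\class^2$.

\subsection{The constrained critical points}
Put
\[
\nabla f=f(\cdot+\omega)-f,\qquad\nabla^-f=f-f(\cdot-\omega),\qquad\Pi f=\frac1q\sum_{j=0}^{q-1}f(\cdot+j\omega).
\]
Since $p$ and $q$ are coprime, $\Pi$ is the projection on the frequencies divisible by $q$. On $\ker\Pi$, the operators $\nabla$ and $\nabla^-$ have inverses of norm at most $q$.

We look for $t_j=\theta+j\omega+\xi(\theta+j\omega)$ with $\Pi\xi=0$, and we set $\eta=\nabla\xi$. Then $\partial\Fun/\partial t_j$ is the value at $\theta+j\omega$ of
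\begin{equation}\label{eq:EL}
-\nabla^-\big(\tfrac12(\omega+\eta)^2+E_\eps\big)+E_x,
\end{equation}
where the derivatives of $E$ are evaluated at $(\theta+\xi,\omega+\eta)$. The sequence is critical at fixed phase exactly when this value does not depend on $j$. This condition reads
\begin{equation}\label{eq:fixed}
\eta=\Psi(\eta):=\omega^{-1}(1-\Pi)\Big[(\nabla^-)^{-1}(1-\Pi)E_x-E_\eps-\tfrac12\eta^2\Big].
\end{equation}

Consider the ball $\|\eta\|_{s-1}\le\omega^{5/2}$ in $\ker\Pi$. By \eqref{eq:Ebound}, $\Psi=O_{s-1}(\omega^3)$ on it. In the $H^{s-2}$ norm, the Lipschitz constant of $\Psi$ is at most
\[
C\omega^{-1}\big(q(q\omega^5+\omega^4)+q\omega^4+\omega^3+\max\|\eta\|_{s-1}\big)
\le C\big(\omega^2+\omega^{-1}\max\|\eta\|_{s-1}\big).
\]
The ball is complete for this norm, so $\Psi$ has a fixed point $\eta=O_{s-1}(\omega^3)$. On the segment from $0$ to $\eta$ the Lipschitz constant is $O(\omega^2)$. Hence $\eta-\Psi(0)=O_{s-2}(\omega^5)$.

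Let $\eta_1=\nabla\xi_1$, with $\Pi\xi_1=0$, be the part of $\Psi(0)$ that is linear in $k$. We have shown that
\begin{equation}\label{eq:xi}
\begin{aligned}
\eta,\ \eta_1&=O_{s-1}(\omega^3),&\qquad\eta-\eta_1&=O_{s-2}(\omega^5),\\
\xi,\ \xi_1&=O_{s-1}(\omega^2),&\xi-\xi_1&=O_{s-2}(\omega^4).
\end{aligned}
\end{equation}

For fixed $\theta$, \eqref{eq:fixed} is an equation on the finite set $\theta+\frac1q\ZZ$ modulo $1$. The pointwise bounds make $\Psi$ a contraction there, in the sup norm, on $\{|\eta|\le\omega^{5/2}\}$. This gives the uniqueness required in Section~\ref{sub:V}, and the implicit function theorem gives the $\class^1$ dependence. Part (1) of Proposition~\ref{prop:expansion} follows from \eqref{eq:xi} and \eqref{eq:Ebound}.

Now let $k=k_\Omega$ and take any orbit of type $(p,q)$, where $p$ and $q$ need not be coprime. Its steps $\eps_j$ are $O(1/q)$ by Lemma~\ref{lem:steps}. The vanishing of \eqref{eq:EL} says that $\frac12\eps_j^2+E_\eps$ changes by $O(q^{-5})$ at each step. Hence $\eps_j^2$ is constant up to $O(q^{-4})$, and $\eps_j=\omega+O(q^{-3})$. This proves Proposition~\ref{prop:spectrum}(3).

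If $p$ and $q$ are coprime, it also shows that the orbit is $t(\theta;k)$ for some $\theta$. By (V2), $\Sp_{p,q}(\Omega)$ then corresponds exactly to the critical values of $\Pot_{p,q}$. This proves Proposition~\ref{prop:expansion}(2).

\subsection{The Fourier coefficients}
Let $\|m\|_s\le1$. By (V3), the derivative of $\Pot_{p,q}$ in the direction $m$ is $q\,\Pi\big[\dot E(\theta+\xi,\omega+\eta)\big]$. Taylor's formula, \eqref{eq:Ebound} and \eqref{eq:xi} give
\[
\dot E(\theta+\xi,\omega+\eta)=E^m+E^m_x\xi_1+E^m_\eps\eta_1+O_s(\omega^7)+O_{s-2}(\omega^9),
\]
where $E^m$ and its derivatives are evaluated at $(\theta,\omega)$. The term $O_s(\omega^7)$ is $(\dot E-E^m)(\theta,\omega)$. By \eqref{eq:harm}, the Fourier coefficients of the two remainders at the frequencies $jq$, $j\ge1$, have absolute sum $O(q^{-s-7})$.

The $n$-th Fourier coefficient of $\alpha^2(1-\alpha)^2$ on $[0,1]$ is $-24/(2\pi n)^4$ for $n\ne0$. So the first term gives
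\begin{equation}\label{eq:first}
\widehat{E^m}_{jq}=\frac{6\omega^5}{(2\pi pj)^4}\,\widehat m_{jq}.
\end{equation}

Summation by parts gives $\Pi[E^m_x\xi_1+E^m_\eps\eta_1]=\Pi[\xi_1G^m]$, where
\[
G^m=E^m_x-\nabla^-E^m_\eps=\frac{\omega^4}2\int_0^1\alpha(1-\alpha)^2\big(m(\theta+\alpha\omega)-m(\theta-\alpha\omega)\big)d\alpha .
\]
Put $\nu_n=2\pi n\omega$ and $g(\nu)=\int_0^1\alpha(1-\alpha)^2\sin(\alpha\nu)\,d\alpha$. Then $\widehat{G^m}_n=i\omega^4g(\nu_n)\widehat m_n$. The function $g$ is bounded and Lipschitz, and
\[
g(\nu)=\frac\nu{30}+O(\nu^3),\qquad g(2\pi pj)=\frac6{(2\pi pj)^3}.
\]

By \eqref{eq:fixed}, $\omega\nabla^-\nabla\xi_1=(1-\Pi)G^k$. The operator $\nabla^-\nabla$ has symbol $-4\sin^2(\nu_n/2)$. Hence
\begin{gather*}
\widehat{(\xi_1G^m)}_{jq}=\omega^7\sum_{n+n'=jq}\mu(n,n')\,\widehat k_n\widehat m_{n'},\\
\mu(n,n')=\frac{g(\nu_n)g(\nu_{n'})}{4\sin^2(\nu_n/2)},
\end{gather*}
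with $\mu=0$ when $q\mid n$. Note that $\mu$ is symmetric, because $\nu_n+\nu_{n'}=2\pi pj$.

If $0<|n|\le q/(4p)$, then $\mu=g(2\pi pj)/(30\nu_n)+O(1)$ and $1/\nu_{n'}=O(1)$. With the convention $1/0=0$, it follows that
\[
\mu(n,n')=\frac{g(2\pi pj)}{60\pi\omega}\Big(\frac1n+\frac1{n'}\Big)+
\begin{cases}O(1)&\text{if }\min(|n|,|n'|)\le q/(4p),\\ O(q^2)&\text{otherwise.}\end{cases}
\]
In every term $\max(|n|,|n'|)\ge jq/2$. By the Cauchy--Schwarz inequality, the two errors contribute $O((jq)^{-s})$ and $O(q^{2-s}(jq)^{-s})$ to the sum. Therefore
\begin{equation}\label{eq:second}
\widehat{(\xi_1G^m)}_{jq}=\frac{6\omega^5}{(2\pi p)^4}\cdot\frac{p^2}{30qj^3}\,\widehat{\Bil(k,m)}_{jq}+O\big(\omega^7(jq)^{-s}\big).
\end{equation}

Since $6q\omega^5/(2\pi p)^4=6p/(2\pi q)^4$, formulas \eqref{eq:first} and \eqref{eq:second} prove \eqref{eq:lin}. For $k=0$ the function $\Pot_{p,q}$ is constant. Integrating \eqref{eq:lin} along $\tau k$, $0\le\tau\le1$, gives \eqref{eq:nonlin}. \qed

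\section{Structure of the area spectrum}\label{app:spectrum}

For an orbit of type $(p,q)$, put $\alpha_j=\phi_{j+1}-\phi_j$, $d_j=\min(\alpha_j,\pi-\alpha_j)$ and $\Sigma=\sum_{j=0}^{q-1}d_j$.

\begin{lemma}\label{lem:steps}
There are constants $c,C>0$, locally uniform in $\Omega\in\Dom^7$, with the following properties.
\begin{enumerate}
\item The action is at least $c\Sigma$, and $\Sigma\ge c$.
\item $\max d_j\le e^{C\Sigma}\min d_j$.
\item If $\max d_j\le c$, then either $d_j=\alpha_j$ for all $j$, or $d_j=\pi-\alpha_j$ for all $j$.
\end{enumerate}
In particular, $\alpha_j=O(1/q)$ for fixed $p$. For a fixed type, the numbers $d_j$ are bounded below, locally uniformly in $\Omega$.
\end{lemma}

\begin{proof}
The reflection law reads
\[
\int_0^{\alpha_j}\varrho(\phi_j+u)\sin u\,du=\int_0^{\alpha_{j-1}}\varrho(\phi_j-u)\sin u\,du .
\]
The two integrals also agree when both are taken over $[0,\pi]$, since each is then a width of $\Omega$. As $\varrho$ is positive and Lipschitz, we get $|\alpha_j-\alpha_{j-1}|\le Cd_{j-1}^2$. This gives (3). It also gives $d_j\le d_{j-1}(1+Cd_{j-1})$, and hence (2). In the two cases of (3), $\Sigma$ equals $2\pi p$ or $(q-2p)\pi$. So $\Sigma\ge c$ in all cases.

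Place the origin inside $\Omega$. The action is $\frac12\sum h(\phi_j)|x_{j+1}-x_{j-1}|$. The chord $x_{j-1}x_{j+1}$ makes the angle $\alpha_j$ with the tangent at $x_{j+1}$, so its length is at least $c\sin\alpha_j$. This proves (1).

The last statements follow from (1)--(3) and the bound $\Sigma\le2\pi p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spectrum}]
Part (3) was proved in Appendix~\ref{app:estimates}.

\smallskip
(1) By Lemma~\ref{lem:steps}, the orbits of a fixed type form a compact set. In arclength coordinates the action is a $\class^7$ function $A$ of $q$ variables. Its Hessian is cyclically tridiagonal with nonzero off-diagonal entries, so it has corank at most $2$.

Near an orbit, split the variables as $(u,y)$ with $u\in\RR^2$ and $A_{yy}$ invertible. Solve $A_y=0$ by a $\class^6$ map $y(u)$. The function $f(u)=A(u,y(u))$ has differential $A_u(u,y(u))$, so it is $\class^7$. The actions of nearby orbits are critical values of $f$.

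We now use Yomdin's theorem \cite{Yo}: the critical values of a $\class^r$ function on a closed ball of $\RR^n$ can be covered by $O(\delta^{-n/r})$ intervals of length $\delta$. With $n=2$ and $r=7$, this proves (1).

\smallskip
(2) By Lemma~\ref{lem:steps}, an orbit of action at most $T$ has all $d_j=O(1/q)$. For large $q$ it falls under one of the two cases of Lemma~\ref{lem:steps}(3). In the first case the action is $2pa-O(q^{-2})$, since each chord cuts off an area $O(q^{-3})$.

For the second case put $\psi_j=\phi_j-j\pi$, a decreasing sequence. Let $y_j(\psi)=(-1)^jx(\psi+j\pi)$, which parametrizes the boundary of $(-1)^j\Omega$. Its support function is $h_j=h(\cdot+j\pi)$ and its radius of curvature is $\varrho_j=\varrho(\cdot+j\pi)$. Put $c_j=\det(y_{j+1},y_j)$ and
\[
K_j=\iint_{\psi_{j+1}<u<w<\psi_j}\varrho_{j+1}(u)\varrho_j(w)\sin(w-u)\,du\,dw .
\]
We have $\det(x_j,x_{j+1})=\det(y_{j+1}(\psi_{j+1}),y_j(\psi_j))$. Integrating $K_j$ once gives
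\[
\det(x_j,x_{j+1})=\frac{c_j(\psi_j)+c_j(\psi_{j+1})}2+\frac12\int_{\psi_{j+1}}^{\psi_j}(h_0\varrho_1+h_1\varrho_0)-K_j .
\]
The first terms cancel over a period, because $c_{j+1}=-c_j$ and $c_q(\psi_q)=c_0(\psi_0)$. The integrand $h_0\varrho_1+h_1\varrho_0$ is $\pi$-periodic, and $\psi_0-\psi_q=(q-2p)\pi$. So the action of any polygon of this type is
\begin{equation}\label{eq:antipodal}
(q-2p)v-\sum_{j=0}^{q-1}K_j .
\end{equation}
In the second case $K_j=O(q^{-3})$, which proves (2).

\smallskip
(4) The sets $\Sp_{1,q}(\Omega)$ are nonempty for large $q$. By (3), every neighborhood of $2a$ contains at least $Q/2$ points of the spectrum that are $cQ^{-3}$-separated, for all large $Q$. A thin set contains only $O(Q^{6/7})$ such points.

For $v$, take $q=2p+1\ge3$. Let $\kappa_q$ be the minimum of $\sum K_j$ over all sequences $\psi_0\ge\dots\ge\psi_q=\psi_0-\pi$. Equal steps show that $0\le\kappa_q\le Cq^{-2}$.

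A minimizer has no step of length zero. Otherwise some zero step is adjacent to a positive one, and moving their common endpoint by $\tau$ into the positive step gains at least $c\tau$ and costs $O(\tau^3)$. So a minimizer is an orbit, and $v-\kappa_q\in\Sp(\Omega)$ by \eqref{eq:antipodal}.

Inserting the midpoint of its longest step twice shows that $\kappa_{q+2}\le\kappa_q-cq^{-3}$. We conclude as for $2a$.
\end{proof}

\begin{lemma}\label{lem:noncoinc}
Non-coincident domains are residual in $\Dom^r$ and in $\Sym^r$.
\end{lemma}

\begin{proof}
For $c\in\QQ$, the set $\{v=ca\}$ is closed. Suppose that it has an interior point, which we may take smooth, of perimeter $\ell$. Replacing $h$ by $h+\tau$ adds $\ell\tau+\pi\tau^2$ to both $v$ and $a$, so $c=1$. But $v=a$ forces central symmetry, which a small multiple of $\cos3\phi$ destroys. So the set is nowhere dense.

Now fix $n\in\NN$ and a type $(p,q)$. The condition $2na\notin\Sp_{p,q}(\Omega)$ is open by Lemma~\ref{lem:steps}. To prove density, start from a smooth $h$ and add a small even trigonometric polynomial $f$ of degree at most $2q$. Let $G(f,\phi)$ be the action of the polygon $(\phi_j)$ minus $2na$.

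At an orbit, the derivative of $G$ in a direction $f_1$ is
\[
\sum_jf_1(\phi_j)|x_{j+1}-x_{j-1}|-2n\int_0^{2\pi}f_1\varrho\,d\phi .
\]
It is negative for $f_1(\phi)=\prod_j(\cos\phi-\cos\phi_j)^2$. So the orbits with $G=0$ lie in the regular part of the hypersurface $\{G=0\}$. They are critical points of the projection $(f,\phi)\mapsto f$ restricted to it. By Sard's theorem, almost every small $f$ has no such orbit.
\end{proof}

\end{document}
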